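# Pro-ℓ birational anabelian geometry: a Hom-form over arbitrary ground fields

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a prime number $\ell$. The fields $K$ and $L$ below have characteristic $\ne\ell$. We write $K^{\rm i}$ for the perfect closure of $K$ and $K^\ell$ for the maximal pro-$\ell$ Galois extension of $K^{\rm i}$. We set $G^\ell_K={\rm Gal}(K^\ell|K^{\rm i})$ and $G_K={\rm Aut}(\bar K|K)$. Homomorphisms of profinite groups are continuous.

Pop [P1] proved that for function fields of transcendence degree $>1$ over $\bar{\mathbb F}_p$, every isomorphism $G^\ell_L\to G^\ell_K$ comes from the fields. He also observed that this fails for surjections, since one can map through the free Galois group of a curve. Such a map collapses the decomposition groups of infinitely many prime divisors. We show that this collapsing is the only obstruction to a Hom-form. The ground fields need not be algebraically closed, and the homomorphism need not be open.

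Let $L|k$ be a function field with ${\rm td}(L|k)>1$ over an arbitrary field $k$. A *prime divisor* is a $\bar k$-valuation $w$ of $\bar L$ whose residue field has transcendence degree ${\rm td}(L|k)-1$. Its inertia and decomposition groups in $G_{L\bar k}$ are $T_w\subset Z_w$. A property holds for *almost all* $w$ if it holds above all but finitely many Weil prime divisors of a normal model of $L\bar k|\bar k$. We use *infinitely many* $w$ in the same sense. Neither notion changes if one changes the model or replaces $L$ by a finite extension.

Let $K$ be a field satisfying

$$(*)\qquad \mu_\ell\subset K,\quad\text{and either }\ {\rm char}(K)>0\ \text{ or }\ \bar{\mathbb Q}\subset K .$$

We view a homomorphism $\Phi:G^\ell_L\to G^\ell_K$ also as a map on $G_L$. It is *induced* by a place $\phi:K^\ell\to L^\ell\cup\{\infty\}$ if
$$\sigma\circ\phi=\phi\circ\Phi(\sigma)\qquad\text{for all }\sigma\in G_L .$$
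The *dimension* of $\phi$ is the transcendence degree over $k$ of the field generated by its finite values. A pro-$\ell$ group is *large* if it has free pro-$\ell$ quotients of every finite rank.

**Theorem 1.** *Let $L|k$ be as above, let $K$ be any field satisfying $(*)$, and let $\Phi:G^\ell_L\to G^\ell_K$ be any homomorphism. Then $\Phi$ is induced by a place of dimension $>1$ if and only if $\Phi(Z_w)$ is large for almost all $w$. The place is unique up to Frobenius twists.*

For open homomorphisms one can say more. Call $\Phi$ *inertial* if, for almost all $w$, the group $\Phi(T_w)$ lies in the inertia group of some valuation of $K^\ell$ of residue characteristic $\ne\ell$. Say that $\Phi$ *factors through a curve* if it factors through $G_L^\ell\to G^\ell_{E}$ for a relatively algebraically closed subfield $k\subset E\subset L$ with ${\rm td}(E|k)=1$.

**Theorem 2.** *Suppose in addition that $K|k'$ is a function field with ${\rm td}(K|k')>1$, and that $\Phi$ is open.*

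1. *$\Phi$ is induced by a field embedding of dimension $>1$ if and only if $\Phi(Z_w)$ is non-Abelian for almost all $w$.*
2. *If $\Phi$ is inertial, then it is induced by such an embedding or it factors through a curve.*
3. *If $k(\mu_{\ell^\infty})|k$ is infinite, for instance if $k$ is finite, then $\Phi$ is always inertial.*

**Corollary.** *Let $K|k'$ and $L|k$ be function fields of transcendence degree $>1$, both satisfying $(*)$.*

1. *If $k$ and $k'$ are algebraic closures of prime fields, there is a canonical bijection*
$${\rm Hom}(K^{\rm i},L^{\rm i})/{\rm Frob}\ \longrightarrow\ \{\Phi\text{ open}\mid \Phi(Z_w)\text{ non-Abelian for almost all }w\}/{\rm Inn}(G^\ell_K).$$
2. *For arbitrary $k$ and $k'$, there is a canonical bijection*
$${\rm Isom}(K^{\rm i},L^{\rm i})/{\rm Frob}\ \longrightarrow\ {\rm Isom}(G^\ell_L,G^\ell_K)/{\rm Inn}(G^\ell_K).$$

**Remarks.**

1) Each part of the Corollary contains the bijection of [P1]. Over $\bar{\mathbb F}_p$, the divisorial subgroups and the geometric sets of prime divisors can be read off from $G^\ell_L$, see [P1], §§1–2. So in that case the criterion is purely group theoretic.

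2) The subject goes back to Bogomolov [Bo]. The Isom-form for Abelian-by-central quotients over $\bar{\mathbb F}_p$ is due to Bogomolov–Tschinkel [B–T1], [B–T3] and Pop [P2]. The recent preprints [O1], [O2] extend it to all algebraically closed ground fields, also modulo $\ell$. Part 2 of the Corollary follows from them when $k$ and $k'$ are algebraically closed. These results need a smaller quotient of the Galois group than ours, but they concern isomorphisms only. We use none of them.

Among earlier results on homomorphisms, those of Mochizuki [Mo] and Corry–Pop [Co–P] are relative to a sub-$p$-adic base. That of Pop [P3] starts from a morphism of decomposition graphs which respects given rational quotients.

3) Two questions are not settled here. For $k=k'=\bar{\mathbb F}_p$, we do not know whether an open homomorphism which is not inertial must factor through a curve. We also do not remove the hypothesis $\bar{\mathbb Q}\subset K$ in characteristic zero.

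*Outline of the proof.* An element $t\in K^\ell\setminus\{0,1\}$ defines a map from an open subgroup of $G_{L\bar k}$ to the pro-$\ell$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. This map may be ramified along infinitely many divisors. Using Albanese varieties, we show that for suitable $t$ it nevertheless comes from a pencil on $L$. Contracting divisors by a quotient of the Albanese variety is an idea found in Totaro [T]; compare [B–P–S].

Comparing three pencils turns the Kummer classes of $K^\ell$ into classes of functions, and a five-term relation then recovers addition. These two steps follow the theme of [B–T2], [C–P] and [B–R–T], namely that multiplicative maps which preserve algebraic dependence are rigid.

*Plan of the paper.* Section 1 contains the valuation theory needed on the side of $K$, and Section 2 the geometry needed on the side of $L$. Section 3 constructs a field embedding from three axioms. In Section 4 we verify the axioms and deduce the results above.

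## 1. Local theory for closed subgroups

Let $K$ satisfy $(*)$, and put $\Omega=K^\ell$ and $G=G^\ell_K$. Since $K$ is not formally real, $G$ is torsion free. Let $c\subset\Omega$ be the field of elements algebraic over the prime field, and let $\chi:G\to\mathbb Z_\ell^\times$ be the cyclotomic character. Either $c=\bar{\mathbb Q}\subset K$, or $c=(c\cap K)(\mu_{\ell^\infty})$ has positive characteristic. Hence $\chi(G)$ is trivial or isomorphic to $\mathbb Z_\ell$, and $\ker\chi$ acts trivially on $c$.

### A) *Decomposition groups*

Call a valuation $v$ of $\Omega$, possibly trivial, *tame* if its residue characteristic is $\neq\ell$. Then $Kv$ again satisfies $(*)$. Let $T_v\subset Z_v\subset G$ be the inertia and decomposition groups. The following is standard ramification theory.

**Fact 1.1.** For tame $v$ one has $\Omega v=(Kv)^\ell$ and $Z_v/T_v=G^\ell_{Kv}$. The group $T_v$ is Abelian, and $Z_v$ acts on it through $\chi$. In the fixed field of a subgroup of $Z_v$, the principal units form an $\ell$-divisible group. Conjugate valuations which are comparable are equal.

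**Lemma 1.2.**

1. *Let $v_1,v_2$ be incomparable tame valuations with finest common coarsening $v$. Then $Z_{v_1}\cap Z_{v_2}\subset T_v$. In particular, this intersection is trivial if $v_1,v_2$ are independent.*
2. *Let $v$ be tame, let $1\ne\tau\in T_v$, and let $\sigma\in G$ commute with $\tau$. Then $\sigma$ fixes a non-trivial coarsening of $v$, and $\chi(\sigma)=1$.*

*Proof.* To (1): This is F. K. Schmidt's argument. Passing to $\Omega v$, we may assume that $v_1,v_2$ are independent. Let $M$ be the fixed field of $Z_{v_1}\cap Z_{v_2}$. Coarsenings of $v_i|_M$ prolong uniquely to $\Omega$, so $v_1,v_2$ remain independent on $M$. By approximation, every element of $M^\times$ is a product of a principal $v_1$-unit and a principal $v_2$-unit. It is therefore an $\ell$-th power, and $M=\Omega$.

To (2): Let $v'$ be the finest common coarsening of $v$ and $\sigma v$. These two valuations are equal or incomparable, and $\tau$ fixes both. So $\tau\in T_{v'}$ by (1), and $v'$ is non-trivial. Both $v'$ and $\sigma v'$ are coarsenings of $\sigma v$, hence they are equal. Finally $\tau=\sigma\tau\sigma^{-1}=\tau^{\chi(\sigma)}$. ∎

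### B) *Recognizing inertia elements*

**Definition/Remark 1.3.** A closed subgroup $N\subset G$ is *non-local* if it fixes no non-trivial tame valuation.

For any closed $N$, Zorn's lemma gives a minimal $N$-stable valuation ring of $\Omega$ containing $1/\ell$. Let $v_N$ be its valuation. Minimality means that the image of $N$ in $G^\ell_{Kv_N}$ is non-local. If $N$ is non-Abelian, then $v_N$ is unique by Lemma 1.2 (1).

The next result is due to Engler–Koenigsmann [E–K] for odd $\ell$ and to Engler–Nogueira [E–N] for $\ell=2$; see also [Ko]. The exceptions for $\ell=2$ involve torsion, so they do not occur here.

**Fact 1.4.** Let $Z\subset G$ be a closed subgroup which is not procyclic and has a non-trivial Abelian closed normal subgroup. Then $Z$ fixes a non-trivial tame valuation.

**Proposition 1.5.** *Let $Z\subset G$ be closed and non-Abelian, and let $T$ be a procyclic normal subgroup of $Z$. Then $T\subset T_v$ for $v=v_Z$.*

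*Proof.* Put $A=Z\cap T_v$, and suppose $T\not\subset A$. Fact 1.4, applied to $Kv$, gives $Z/A\cong\mathbb Z_\ell$. Hence $A\ne1$, $T\cap A=1$, and $TA$ is open in $Z$. The normal subgroups $T$ and $A$ commute, so $\chi(TA)=1$. As $\chi(Z)$ is torsion free, $\chi(Z)=1$. Thus $A$ is central with procyclic quotient, and $Z$ is Abelian, a contradiction. ∎

### C) *Independent conjugates*

**Proposition 1.6.** *Let $N$ be non-local, let $N'\subset N$ be open, and let $v$ be a non-trivial tame valuation. Then the orbit $N'v$ contains infinitely many pairwise independent valuations.*

*Proof.* The group $N$ does not fix $v$, so it is non-trivial and hence infinite.

First, every open subgroup of $N$ is non-local. Otherwise an open normal subgroup fixes a non-trivial tame valuation $u$, and also its finitely many $N$-conjugates. These are pairwise dependent by Lemma 1.2 (1). Their finest common coarsening is then non-trivial and fixed by $N$, a contradiction.

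Let $S$ be the group of those $\sigma\in N'$ for which $\sigma v$ and $v$ are dependent. It is the union of the chain of groups $S_u=N'\cap Z_u$, where $u$ runs through the non-trivial coarsenings of $v$. We must show that $S$ has infinite index, and we may assume that its closure $\bar S$ is open.

Each $S_u$ is then a proper closed subgroup of the pro-$\ell$ group $\bar S$. So the annihilators $A_u\subset{\rm Hom}(\bar S,\mathbb Z/\ell)$ of the $S_u$ form a chain of non-zero spaces with zero intersection. By transfinite induction, choose a cofinal sequence $(u_\alpha)_{\alpha<\delta}$ of successively coarser valuations, with $\delta$ a limit ordinal, and characters $\chi_\alpha\in A_{u_\alpha}\setminus A_{u_{\alpha+1}}$.

The $\chi_\alpha$ are linearly independent, so they map $\bar S$ onto $(\mathbb Z/\ell)^\delta$. They map $S$ into the subgroup of eventually vanishing families, which has infinite index. ∎

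### D) *The punctured line*

**Fact 1.7.** Let $S\subset c$ be finite and $X=\mathbb A^1_c\setminus S$.

1. The maximal pro-$\ell$ quotient $\pi_1^\ell(X)$ is free of rank $|S|$. It is unchanged by base change to an algebraically closed field.
2. For $S=\{0,1\}$ it has free generators $\mathsf x,\mathsf y$ such that the inertia groups at $0,1,\infty$ are the conjugates of $\langle\mathsf x\rangle,\langle\mathsf y\rangle,\langle\mathsf{xy}\rangle$. We call these the *cusp groups*.
3. For $S=\{0,1\}$, a field $cK\subset M\subset\Omega$, and $t\in X(M)$, the induced map $G^\ell_M\to\pi_1^\ell(X)$ sends the inertia group of any tame valuation into a cusp group.

Over $\bar c$, parts (1) and (2) are in [SGA1], XIII. They descend to $c$, because $G_c$ has order prime to $\ell$ and acts trivially on the Frattini quotient $\mu_\ell^{S}$, hence trivially on the whole group.

Part (3) is clear for valuations trivial on $c$. Otherwise $c=\bar{\mathbb Q}$. By Grothendieck's specialization theorem, every Galois $\ell$-cover of $X$ extends to an étale cover over the valuation ring of $c$. By Abhyankar's lemma it is locally a union of Kummer covers along the sections $0,1,\infty$. This gives (3) in every finite quotient, and then (3) itself by compactness.

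## 2. ℓ-adic characters and pencils

In this section $k$ is algebraically closed. The letter $L'$ denotes a finite extension of $L$, which we enlarge when needed. In any pro-$\ell$ quotient of $Z_w\cap G_{L'}$, the image of inertia is procyclic and central.

### A) *Pencils*

Put
$$\mathcal H=\varinjlim_{L'}{\rm Hom}(G_{L'},\mathbb Q_\ell).$$
A class $a\in\mathcal H$ *vanishes* on a closed subgroup $C\subset G_L$ if it is zero on $C\cap G_{L'}$. This does not depend on the field $L'$ over which $a$ is defined.

Fix an isomorphism $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$. Kummer theory embeds the $\mathbb Q$-vector space $P=\bar L^\times/k^\times$ into $\mathcal H$, and we write $[f]$ for the class of $f$. Each prime divisor $w$ has values in $\mathbb Q$. Restriction to $T_w$ defines a linear form $r_w:\mathcal H\to\mathbb Q_\ell$ with $r_w[f]=w(f)$.

We call $a$ *ramified* at $w$ if $r_w(a)\ne0$, and *finitely ramified* if $r_w(a)=0$ for almost all $w$. By purity, a finitely ramified class is a character of $\pi_1(U)$ for a smooth model $U$ of some $L'$. By de Jong [J] we may assume that $U$ is the complement of a strict normal crossings divisor in a smooth projective variety.

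A *pencil* is an algebraically closed field $k\subset E\subset\bar L$ with ${\rm td}(E|k)=1$. Let $\mathcal H(E)$ be the space of classes vanishing on $G_{LE}$. A prime divisor is *$E$-horizontal* if it is trivial on $E$, and *$E$-vertical* otherwise. For large $L'$, the field $E'=E\cap L'$ has algebraic closure $E$ and $L'|E'$ is regular. Then $G_{L'}/G_{L'E}=G_{E'}$.

**Fact 2.1.**

1. If $w$ is $E$-horizontal and $0\ne a\in\mathcal H(E)$, then $a$ vanishes on $T_w$ but not on $Z_w$.
2. Let $E_1\ne E_2$ be pencils. Then almost all $w$ are horizontal for at least one of them. The groups $G_{LE_1}$ and $G_{LE_2}$ generate an open subgroup of $G_L$. In particular $\mathcal H(E_1)\cap\mathcal H(E_2)=0$.

Indeed, in (1) the residue field $L'w$ is finitely generated over $E'$, so the decomposition group has open image in $G_{E'}$. In (2), the two pencils define a dominant map to a surface. It is flat on a dense open set, so it contracts only finitely many divisors to points. Further, $L'E_1$ is finitely generated over the regular extension $E_1E_2'$ of $E_2'$, so $G_{L'E_1}$ has open image in $G_{E_2'}$.

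It follows from (2) that $[f]\in\mathcal H(E)$ if and only if $f\in E$.

**Lemma 2.2.** *Let $\rho$ be a homomorphism from $G_{L'}$ to a pro-$\ell$ group, unramified at almost all $E$-horizontal $w$. Take $L'$ large as above, and put $\Gamma=G_{L'E}$. Then $\rho(\Gamma)$ is finitely generated, and $\rho(\Gamma)=\rho(\Gamma\cap Z_w)$ for almost all $E$-vertical $w$.*

*Proof.* Choose a smooth morphism $U\to C$ of smooth models of $L'$ and $E'$, with irreducible geometric fibers, such that $\rho$ is unramified along all horizontal divisors of $U$. By purity, $\rho|_\Gamma$ factors through $\Pi=\pi_1^\ell(U_E)$, where $U_E$ is the geometric generic fiber. This group is finitely generated, because $H^1(U_E,\mathbb Z/\ell)$ is finite.

The finitely many connected $\mathbb Z/\ell$-covers of $U_E$ spread out over a finite cover of a dense open subset of $C$. By Bertini–Noether they remain irreducible over almost all closed points. So for almost all vertical $w$, no non-zero character $\Pi\to\mathbb Z/\ell$ vanishes on $\Gamma\cap Z_w$. Hence $\Gamma\cap Z_w$ maps onto $\Pi$. ∎

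### B) *Characters from semi-Abelian varieties*

Let $A$ be a semi-Abelian variety over $k$, and let $\alpha:T_\ell A\to\mathbb Q_\ell$ be linear. For a field $F\supset k$ and $f\in A(F)$, let $\alpha[f]$ be the composite of $\alpha$ with the Kummer map $G_F\to T_\ell A$ of $f$. It is additive in $f$ and zero for $f\in A(k)$.

Call $\alpha$ *reduced* if it is non-zero on $T_\ell B$ for every semi-Abelian subvariety $B\neq0$. One can always make $\alpha$ reduced, by dividing $A$ by the largest $B$ on which it vanishes.

**Lemma 2.3.**

1. *Let $U$ be a dense open subset of a smooth projective $k$-variety. Every character $\pi_1(U)\to\mathbb Q_\ell$ has the form $\alpha[f]$, with $f:U\to A$ a morphism and $\alpha$ reduced.*
2. *Let $F$ be a function field over an algebraically closed field $F_0\supset k$. If $f\in A(F)$, $\alpha$ is reduced and $\alpha[f]=0$, then $f\in A(F_0)$.*

*In particular, for reduced $\alpha$ and $f\in A(\bar L)$, one has $\alpha[f]\in\mathcal H(E)$ if and only if $f\in A(E)$.*

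*Proof.* To (1): The map from $U$ to its semi-Abelian Albanese variety induces a surjection $\pi_1^{\ell,{\rm ab}}(U)\to T_\ell{\rm Alb}(U)$ with finite kernel, see [S–S].

To (2): View $f$ as a morphism on a smooth model $D$ of $F|F_0$. The differences of points of $f(D)$ generate a semi-Abelian subvariety $B$. It is defined over $k$, since its torsion points are dense in it. For large $n$ the map
$$D^{2n}\to B,\qquad (x_i,y_i)_i\mapsto\textstyle\sum_i\big(f(x_i)-f(y_i)\big)$$
is dominant, so it has open image on fundamental groups. By additivity the pull-back of $\alpha|_{T_\ell B}$ is zero. Hence $\alpha$ vanishes on $T_\ell B$, and $B=0$.

For the last assertion take $F=L'E$ and $F_0=E$. ∎

**Corollary 2.4.** *If a non-zero finitely ramified class vanishes on $Z_w$ for infinitely many $w$, then it lies in $\mathcal H(E)$ for some pencil $E$.*

*Proof.* Write the class as $\alpha[f]$ with $\alpha$ reduced. By Lemma 2.3 (2), $f$ contracts infinitely many divisors to points. So its image is a curve. ∎

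**Proposition 2.5.** *Let $0\ne a_i\in\mathcal H(E_i)$, $i=1,2,3$, satisfy $a_1+a_2=a_3$. Suppose that $E_1\ne E_2$ and that $a_1$ is ramified somewhere. Then $a_1,a_2\in\lambda P$ for some $\lambda\in\mathbb Q_\ell^\times$.*

*Proof.* By Fact 2.1 (2) the three pencils are distinct. A prime divisor at which one $a_i$ ramifies is ramified for two of them, so it is vertical for two of the pencils. Hence the $a_i$ are finitely ramified.

Apply Lemma 2.3 (1) to $a_1$ and $a_2$. Take the product of the two semi-Abelian varieties with the sum of the two linear forms, and make this form reduced. We obtain $a_1=\alpha[f_1]$ and $a_2=\alpha[f_2]$, with a single $A$ and a single reduced $\alpha$. Put $f_3=f_1+f_2$. Then $f_i\in A(E_i)$, so the closure of the image of $f_i$ is an irreducible curve $X_i\subset A$.

Since $E_1\neq E_2$, we have $X_1+X_2\subset X_3$. Thus $X_3=X_1+x_2=x_1+X_2$ for all $x_1\in X_1$ and $x_2\in X_2$. So the reduced identity component $B$ of the stabilizer of $X_3$ has dimension one, and $X_1,X_2$ are cosets of $B$. After translating, $f_1,f_2\in B(\bar L)$.

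If $B$ were an elliptic curve, $a_1$ would be everywhere unramified. Hence $B\cong\mathbb G_m$, which gives the assertion. ∎

### C) *Free quotients*

Let $\mathsf F$ be the free pro-$\ell$ group on $\mathsf x,\mathsf y$, with cusp groups as in Fact 1.7. We use three standard facts about free pro-$\ell$ groups, see [R–Z], Chapters 7–8. Closed subgroups are free. The center is trivial in rank $>1$. A finitely generated closed normal subgroup of infinite index is trivial.

**Proposition 2.6.** *Let $\rho:G_{L'}\to\mathsf F$ map the inertia group of almost every $w$ into a cusp group. Let $a,b\in\mathcal H$ be the coordinates of $G_{L'}\to\mathsf F^{\rm ab}=\mathbb Z_\ell^2$. If $a,b$ are linearly independent and one of them is ramified somewhere, then $a,b\in\mathcal H(E)$ for some pencil $E$.*

*Proof.* The hypotheses persist when $L'$ is enlarged. Write $H=\rho(G_{L'})$, and take $T_w,Z_w$ inside $G_{L'}$. Since $\rho(T_w)$ is central in the free group $\rho(Z_w)$, we have:

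$$(\dagger)\qquad\text{if }\rho(T_w)\ne1,\text{ then }\rho(T_w)\text{ has finite index in }\rho(Z_w).$$

*Claim.* After enlarging $L'$, there are a non-zero character $\beta:H\to\mathbb Q_\ell$ and a pencil $E$ with $\beta\rho\in\mathcal H(E)$.

The Claim suffices. By Fact 2.1 (1) and $(\dagger)$, the map $\rho$ is unramified at all $E$-horizontal $w$. By Lemma 2.2, $\rho(G_{L'E})$ is a finitely generated normal subgroup of $H$. It lies in $\ker\beta$, so it has infinite index and is trivial. Hence $a,b\in\mathcal H(E)$.

We prove the Claim in two cases.

*Case 1: $\rho$ is ramified at infinitely many $w$.* Let $\mathsf F$ act on $R=\mathbb Z_\ell[[s,t]]$ by the affine maps
$$\mathsf x:z\mapsto(1+s)z,\qquad \mathsf y:z\mapsto(1+t)z+1 .$$
This is a form of the Magnus representation. Choose $h_1,h_2\in H$ whose images $(m_i,n_i)\in\mathbb Z_\ell^2$ are independent. Then $h_i$ acts by $z\mapsto\gamma_iz+\delta_i$, where
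$$\gamma_i\equiv1+m_is+n_it \bmod (s,t)^2,\qquad \delta_i\equiv n_i\bmod (s,t).$$
The maps $h_1h_2$ and $h_2h_1$ differ by the constant
$$\Delta=(\gamma_1-1)\delta_2-(\gamma_2-1)\delta_1\equiv(m_1n_2-m_2n_1)\,s \bmod (s,t)^2 .$$
So $\Delta\ne0$.

Since $R=\varprojlim\mathbb Z_\ell[(\mathbb Z/\ell^n)^2]$, every non-zero element of $R$ stays non-zero under some specialization $1+s\mapsto\zeta_1$, $1+t\mapsto\zeta_2$ with $\zeta_i\in\mu_{\ell^n}$. Apply this to $\Delta\cdot t\cdot(s+t+st)$. We get a homomorphism
$$\theta:\mathsf F\to\mathbb Z_\ell[\mu_{\ell^n}]\rtimes\mu_{\ell^n}$$
such that $\theta(H)$ contains a non-zero translation. Since $\zeta_2\ne1$ and $\zeta_1\zeta_2\ne1$, all cusp groups have finite image under $\theta$.

Enlarge $L'$ so that $\theta(H)$ consists of translations. It is still non-zero, so composing with a suitable linear form gives a character $\beta\neq0$ of $H$. By $(\dagger)$, the class $\beta\rho$ vanishes on $Z_w$ for almost all $w$ at which $\rho$ is ramified. In particular it is finitely ramified, and Corollary 2.4 proves the Claim.

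*Case 2: $\rho$ is unramified at almost all $w$.* We may assume that $a,b$ are characters of $\pi_1(Y\setminus S)$, with $Y$ smooth projective and $S$ a strict normal crossings divisor. They do not both extend to $Y$. After a change of basis of their span, there is a component of $S$ along which $a$ is ramified and $b$ is not.

Let $S_1$ be the union of the components of $S$ along which $b$ is ramified. Let $S_0\neq\emptyset$ be the union of the remaining components along which $a$ is ramified. By $(\dagger)$, the class $b$ vanishes on the decomposition group of each component $D$ of $S_0$. If $D$ met $S_1$, then by transversality the restriction of $b$ to $D\setminus S_1$ would be ramified along $D\cap S_1$. Hence $S_0\cap S_1=\emptyset$.

By Lemma 2.3, $b=\alpha[f]$ for a morphism $f:Y\setminus S_1\to A$ which contracts every component of $S_0$ to a point. It remains to show that the image of $f$ is a curve, for then $b$ serves as $\beta\rho$.

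Suppose the image has dimension $\geq2$. Let $X\subset Y$ be a general smooth surface cut out by very ample divisors, with $X=Y$ if $\dim Y=2$. Then $f|_X$ is generically finite. After blowing up points over $X\cap S_1$, it extends to a morphism to a projective variety which contracts $X\cap S_0$. So the intersection matrix of the components of $X\cap S_0$ is negative definite [Mu].

On the other hand, scale $a$ to have values in $\mathbb Z_\ell$. By Kummer theory, its divisor of residues on $Y$ is congruent to a principal divisor modulo every $\ell^n$. So this divisor is numerically trivial. It is supported on the disjoint union of $S_0$ and $S_1$. Its part on $S_0$ therefore restricts to a non-zero $\mathbb Z_\ell$-divisor on $X$ which is supported on $X\cap S_0$ and orthogonal to every component of $X\cap S_0$. This contradicts the non-degeneracy of the intersection matrix. ∎

## 3. Abstract Kummer maps

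We keep the notation of Section 2.

### A) *The axioms*

Let $\Omega$ be a field and $\kappa:\Omega^\times\to\mathcal H$ a homomorphism. We call $\kappa$ an *abstract Kummer map* if there is a set $W$ of pairs $(w,v)$, with $w$ a prime divisor and $v$ a valuation of $\Omega$, such that the following hold.

**Axiom I.** For $(w,v)\in W$, the map $r_w\circ\kappa$ is non-zero and vanishes on the $v$-units.

**Axiom II.** For every pencil $E$ there is an infinite sequence $(w_n,v_n)\in W$ in which the $w_n$ are $E$-horizontal and the $v_n$ are pairwise independent.

**Axiom III.** If $\kappa(t),\kappa(1-t)$ are linearly independent and one of them is ramified somewhere, then both lie in $\mathcal H(E)$ for some pencil $E$.

**Proposition 3.1.** *For every abstract Kummer map there are a field embedding $\phi:\Omega\to\bar L$ and $\lambda\in\mathbb Q_\ell^\times$ such that $\kappa(t)=\lambda[\phi(t)]$ for all $t$. Any two such embeddings, with possibly different $\lambda$, differ by a Frobenius twist.*

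The proof occupies the rest of the section. Call $t\in\Omega\setminus\{0,1\}$ *regular* if $\kappa(1-t)\ne0$ and some prime divisor $w$ satisfies
$$r_w\kappa(t)\ne0=r_w\kappa(1-t).$$
By Axiom III, the classes $\kappa(t),\kappa(1-t)$ then lie in $\mathcal H(E(t))$ for a unique pencil $E(t)$.

**Lemma 3.2.** *Given finitely many $\gamma_j\in{\rm PGL}_2(\Omega)$ and finitely many pencils $E_i$, there is $y\in\Omega$ such that all $\gamma_j(y)$ are regular and $E(\gamma_j(y))\ne E_i$ for all $i,j$.*

*Proof.* We may assume that at least one pencil is given. By Axiom II, choose pairs $(w_{ij},v_{ij})$ and $(w_j',v_j')$ in $W$ such that $w_{ij}$ is $E_i$-horizontal and all the valuations $v_{ij},v'_j$ are pairwise independent. For each chosen pair $(w,v)$, Axiom I gives $\pi_v$ with $v(\pi_v)>0$ and $r_w\kappa(\pi_v)\ne0$. By approximation there is $y$ with
$$v(\gamma_j(y))=v(\pi_v)\ \text{ for }v=v_{ij},\qquad v(1-\gamma_j(y))=v(\pi_v)\ \text{ for }v=v_j' .$$
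Then $\gamma_j(y)$ is regular. Its class is ramified at $w_{ij}$, so it does not lie in $\mathcal H(E_i)$. ∎

### B) *A five-term lemma*

Rational powers of elements of $\bar L^\times$ are well defined up to factors in $k^\times$.

**Lemma 3.3.** *Let $E_1\ne E_2$ be pencils, let $f_i,g_i\in E_i\setminus k$, and let $w_i$ be a $k$-valuation of $E_i$ with*
$$w_i(g_i-1)=1,\qquad m_i:=w_i(f_i)\ne0\qquad(i=1,2).$$
*Let $d\in\bar L^\times$. Suppose that $f_1/f_2$ and $d/f_2$ lie in a pencil $E_3$, and that $g_1/g_2$ and $d/g_2$ lie in a pencil $E_4$. Then $m_1=m_2=:m$, and there are $\alpha,\beta\in k^\times$ with*
$$\alpha\,(f_1/f_2)^{1/m}+\beta\,(d/f_2)^{1/m}=1 .$$

*Proof.* Put $\xi_1=g_1-1$, $\xi_2=g_2-1$ and $\xi_3=\xi_1-\xi_2$. The valuation $w_i$ is centered at a point of the smooth projective curve $C_i$ with function field $k(f_i,g_i)$. At the corresponding point of $C_1\times C_2$, take the monomial valuation extending both. The residue $\vartheta$ of $\xi_1/\xi_2$ is then transcendental over $k$. Prolong this valuation to a valuation $w$ of $\bar L$.

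Let $\Lambda$ be the quotient of $\bar L^\times$ by the $w$-units with residue in $k$. It is a $\mathbb Q$-vector space; we write it additively and denote classes by a bar. If $w$ is non-trivial on a pencil $E$, then $wE\cong\mathbb Q$ and $Ew=k$. So the image of $E^\times$ in $\Lambda$ is a line.

The $\xi_i$ all have value $1$, and $\xi_1/\xi_2$, $\xi_3/\xi_2$ have residues $\vartheta$, $\vartheta-1$. Hence $\bar\xi_1,\bar\xi_2,\bar\xi_3$ are linearly independent. We have $\bar f_i=m_i\bar\xi_i$ and $\bar g_i=0$. The pencil $E_4$ contains $g_1/g_2-1=\xi_3/g_2$, which has positive value. Therefore $\bar d=m_3\bar\xi_3$ for some $m_3\in\mathbb Q$.

The elements $f_1/f_2$ and $d/f_2$ of $E_3$ thus have classes
$$m_1\bar\xi_1-m_2\bar\xi_2\qquad\text{and}\qquad m_3\bar\xi_3-m_2\bar\xi_2 .$$
These are linearly independent, so $w$ is trivial on $E_3$. This gives $m_1=m_2=m_3$.

The residues of $(f_1/f_2)^{1/m}$ and $(d/f_2)^{1/m}$ now lie in $k^\times\vartheta$ and $k^\times(1-\vartheta)$. So the required relation holds in the residue field. It holds in $E_3$ because reduction is injective on $E_3$. ∎

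### C) *Proof of Proposition 3.1*

All auxiliary elements $y$ below are supplied by Lemma 3.2.

*Step 1: the scalar.* Let $x$ be regular. Choose $y$ such that $y$ and $xy$ are regular and $E(y)\ne E(x)$. By Proposition 2.5, $\kappa(x),\kappa(y)\in\lambda P$ for some $\lambda$. Since $r_w(P)\subset\mathbb Q$, either class determines $\lambda$ modulo $\mathbb Q^\times$.

The same $y$ can be used for any two regular elements, so one $\lambda$ works for all of them. Every $z\in\Omega^\times$ is a quotient $(zy)/y$ of regular elements. Hence $\kappa=\lambda\psi$ for a homomorphism $\psi:\Omega^\times\to P$. Note that $\psi(-1)=0$.

*Step 2: lifting regular elements.* Call $(x,y)$ *admissible* if
$$x,\quad y,\quad x/y,\quad (1-x)/(1-y)$$
are regular and $E(x)\ne E(y)$. For such a pair let $f_1,g_1,f_2,g_2,d$ represent the images under $\psi$ of $x,\,1-x,\,y,\,1-y,\,x-y$. We have
$$1-\frac xy=\frac{y-x}{y},\qquad 1-\frac{1-x}{1-y}=\frac{x-y}{1-y},$$
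so the pencils $E_3,E_4$ of Lemma 3.3 exist. The prime divisors in the definition of regularity restrict to valuations $w_i$ with $w_i(f_i)\ne0=w_i(g_i)$. After scaling $g_i$ and $w_i$, we have $w_i(g_i-1)=1$. Thus the lemma applies.

Fix these choices once for each regular element. Then $m_1$ depends only on $x$ and $m_2$ only on $y$. Any two regular elements form admissible pairs with a common $y$, so $m$ is the same for all admissible pairs.

Replace $\psi$ by $\psi/m$ and $\lambda$ by $m\lambda$. The lemma now says that for $z=x/y$ there is $z'\in\bar L\setminus k$ with
$$\psi(z)=[z'],\qquad\psi(1-z)=[1-z'] .\tag{3.1}$$
Every regular $z$ arises in this way. Indeed, choose $y$ such that $y$, $zy$ and $(1-zy)/(1-y)$ are regular and $E(y)\ne E(z)$. Then $E(zy)\ne E(y)$, so $(zy,y)$ is admissible. Since $1,z'$ are linearly independent over $k$, the element $z'$ is determined by (3.1).

*Step 3: multiplication.* Let $(x,y)$ be admissible. There are $\alpha,\beta\in k^\times$ with
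$$(x/y)'=\alpha\, x'/y',\qquad \big((1-x)/(1-y)\big)'=\beta\,(1-x')/(1-y').$$
Computing $\psi(x-y)$ in two ways gives
$$[y'-\alpha x']=[1-y'-\beta(1-x')].$$
As $1,x',y'$ are linearly independent over $k$, we get $\beta=\alpha=1$. So
$$(x/y)'=x'/y'.\tag{3.2}$$

For $z\in\Omega^\times$ put $\phi(z)=(zy)'/y'$, where $y$ and $zy$ are regular, and put $\phi(0)=0$. Given two choices $y_1,y_2$, take $y$ such that the pairs $(y_i,y)$ and $(zy_i,zy)$ are admissible. By (3.2),
$$(zy_i)'/(zy)'=(y_i/y)'=y_i'/y' ,$$
so $\phi(z)$ is well defined.

Choosing $y$ with $y,\ z_2y,\ z_1z_2y$ regular shows that $\phi(z_1z_2)=\phi(z_1)\phi(z_2)$. By construction $\psi(z)=[\phi(z)]$. By (3.2), $\phi(z)=z'$ for regular $z$.

*Step 4: addition.* If $z$ and $1-z$ are both regular, uniqueness in (3.1) gives $\phi(1-z)=1-\phi(z)$. So $\phi(a-b)=\phi(a)-\phi(b)$ whenever $b/a$ and $1-b/a$ are regular.

For arbitrary distinct $a,b\in\Omega^\times$, choose $y$ such that this condition holds for the pairs $(a,y)$, $(b,y)$ and $(a-y,b-y)$. Then
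$$\phi(a-b)=\phi(a-y)-\phi(b-y)=\phi(a)-\phi(b).$$
Interchanging $a$ and $b$ gives $\phi(-1)=-1$. Hence $\phi$ is a field embedding.

*Step 5: uniqueness.* Suppose also $\kappa(t)=\lambda_1[\phi_1(t)]$ for all $t$. Then $\lambda/\lambda_1$ is rational. After a Frobenius twist it equals $m/n$, with integers $m,n$ invertible in $k$.

For regular $t$ put $x=\phi(t)$ and $x_1=\phi_1(t)$. Then $x_1^n/x^m$ and $(1-x_1)^n/(1-x)^m$ are constant. So $x_1$ is separable over $k(x)$, and
$$n\,\frac{dx_1}{x_1}=m\,\frac{dx}{x},\qquad n\,\frac{dx_1}{1-x_1}=m\,\frac{dx}{1-x}.$$
Dividing gives $x_1=x$. Since the regular elements generate $\Omega^\times$, we get $\phi_1=\phi$. ∎

## 4. Proofs of the results of the Introduction

Now $k$ is arbitrary again, and Sections 2 and 3 are applied to $L\bar k|\bar k$. Let $K$ satisfy $(*)$. Put $\Omega=K^\ell$ and $N=\Phi(G_{L\bar k})$.

### A) *Detecting the embedding*

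**Proposition 4.1.** *Suppose that $N$ is non-local, that $\Phi$ is inertial, and that $\Phi(T_w)\ne1$ for infinitely many $w$. Then either $\Phi$ factors through a curve, or $\Phi$ is induced by a field embedding of dimension $>1$, unique up to Frobenius twists.*

*Proof.* Let $W$ be the set of pairs $(w,v)$ with $v$ tame and $1\ne\Phi(T_w)\subset T_v$. It is stable under $G_{L\bar k}$, which acts on $v$ through $\Phi$. Almost every $w$ at which $\Phi$ is ramified occurs in $W$.

*Case 1: for some pencil $E$, the map $\Phi$ is unramified at almost all $E$-horizontal $w$.* Take $L'|L\bar k$ and $\Gamma=G_{L'E}$ as in Lemma 2.2. Infinitely many vertical $w$ occur in $W$, so there is $(w,v)\in W$ with $\Phi(\Gamma)\subset\Phi(Z_w)$.

An element $1\ne\tau\in\Phi(T_w)$ centralizes $\Phi(\Gamma)$. By normality, so does $g\tau g^{-1}\in T_{gv}$ for every $g\in\Phi(G_{L'})$. By Proposition 1.6 we can choose $gv$ independent of $v$. By Lemma 1.2, every element of $\Phi(\Gamma)$ fixes non-trivial coarsenings of both $v$ and $gv$, and is therefore trivial. As $G^\ell_K$ is torsion free, $\Phi(G_{LE})=1$.

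The same then holds for $\sigma E$, for every $\sigma\in G_L$. Since $N$ is infinite, Fact 2.1 (2) forces $\sigma E=E$. So the minimal polynomials over $L^{\rm i}$ of elements of $E$ have coefficients in $E$. Hence $E$ is the algebraic closure of $E\cap L$, and $\Phi$ factors through the curve $E\cap L$.

*Case 2: there is no such pencil.* Then for every pencil $E$ some $(w,v)\in W$ has $w$ horizontal. Its conjugates under an open subgroup stabilizing $E$ are horizontal as well. So Proposition 1.6 gives Axiom II.

We next show that $N$ acts trivially on $c$. Otherwise $\chi(N)\cong\mathbb Z_\ell$, and $\chi\circ\Phi$ defines a non-zero class in $\mathcal H$. By Lemma 1.2 (2) it vanishes on $Z_w$ for all $(w,v)\in W$. So it is finitely ramified, and it lies in some $\mathcal H(E)$ by Corollary 2.4. A pair in $W$ with $w$ horizontal for $E$ now contradicts Fact 2.1 (1).

Fix a compatible system of primitive $\ell^n$-th roots of unity in $\Omega$. Each $t\in\Omega^\times$ has a $\mathbb Z_\ell$-valued Kummer character on its stabilizer in $N$. Composing with $\Phi$ defines a homomorphism $\kappa:\Omega^\times\to\mathcal H$.

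Let $(w,v)\in W$. Kummer characters of $v$-units vanish on inertia at $v$. Kummer theory for the fixed field of $\Phi(T_w)\cong\mathbb Z_\ell$ gives an element $t$ with $r_w\kappa(t)\neq0$. This is Axiom I.

For $t\ne0,1$, let $M$ be the fixed field of the stabilizer of $t$ in $N$. By Fact 1.7, the point $t$ gives a homomorphism $G_{L'}\to G^\ell_M\to\mathsf F$. The coordinates of its Abelianization span the same space as $\kappa(t),\kappa(1-t)$. Since $\Phi$ is inertial, almost all inertia groups map into cusp groups. So Proposition 2.6 gives Axiom III.

Proposition 3.1 now yields an embedding $\phi:\Omega\to\bar L$ with $\kappa(t)=\lambda[\phi(t)]$. It has dimension $>1$, because by Lemma 3.2 more than one pencil $E(t)$ occurs.

Let $\sigma\in G_L$ act on $\mathcal H$ by conjugation. Up to cyclotomic factors depending only on $\sigma$, it sends $[f]$ to $[\sigma f]$ and $\kappa(t)$ to $\kappa(\Phi(\sigma)t)$. So $\sigma\phi\,\Phi(\sigma)^{-1}$ is another embedding as in Proposition 3.1. In characteristic zero it therefore equals $\phi$.

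In positive characteristic it equals ${\rm Frob}^n\circ\phi$ for some $n$, and then
$$\sigma^j\phi\,\Phi(\sigma)^{-j}={\rm Frob}^{nj}\circ\phi\qquad\text{for all }j\geq1.$$
Take a regular $t$, and take $j$ such that $\Phi(\sigma)^j$ fixes $t$ and $\sigma^j$ fixes $\phi(t)$. As $\phi(t)$ is non-constant, $n=0$.

Thus $\sigma\phi=\phi\,\Phi(\sigma)$ for all $\sigma$. In particular $\phi(K)\subset L^{\rm i}$ and $\phi(\Omega)\subset L^\ell$. Conversely, any embedding $\phi_1$ which induces $\Phi$ satisfies $\kappa(t)=\lambda_1[\phi_1(t)]$ for some $\lambda_1\in\mathbb Z_\ell^\times$. So it is a Frobenius twist of $\phi$. ∎

**Remark 4.2.**

1. Suppose that $\Phi(T_w)=1$ for almost all $w$. Then $\Phi|_{G_{L\bar k}}$ factors through $\pi_1^\ell$ of a smooth model. Hence $N$ is finitely generated, and so is $\Phi(Z_w)$ for almost all $w$.
2. Suppose that $\Phi$ factors through a curve. Then $\Phi(Z_w)$ is procyclic for infinitely many $w$, namely for the vertical ones.

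### B) *Proof of Theorem 1*

Suppose first that $\Phi$ is induced by a place $\phi$ of dimension $>1$. The finite values of $\phi$ form a field $\Omega_0\subset\bar L$ which has no cyclic extension of degree $\ell$, and on which $G_L$ acts through $\Phi$. Let $c_0\subset\Omega_0$ be the infinite subfield of elements algebraic over the prime field.

Choose $x_1,x_2\in\Omega_0\cap L^{\rm i}$ algebraically independent over $k$. By Fact 2.1 (2), almost every $w$ is trivial on $\bar k(x)$ for $x=x_1$ or $x=x_2$. For finite $S\subset c_0$, the composite
$$Z_w\to G_{\bar k(x)}\to\pi_1^\ell(\mathbb A^1_{c_0}\setminus S)$$
then has open image, by Fact 1.7 (1). It factors through $\Phi$, since $\Omega_0$ contains all Galois $\ell$-extensions of $c_0(x)$. So $\Phi(Z_w)$ has a free quotient of rank $\ge|S|$, and it is large.

Conversely, let $\Phi(Z_w)$ be large for almost all $w$. Then $N$ is non-Abelian, so $v=v_N$ is unique and is fixed by $\Phi(G_L)$. Let $\bar\Phi:G^\ell_L\to G^\ell_{Kv}$ be the residual homomorphism. The group $\bar\Phi(G_{L\bar k})$ is non-local.

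A non-Abelian free pro-$\ell$ group has no non-trivial Abelian normal subgroup. Since $T_v$ is Abelian, $\bar\Phi(Z_w)$ is therefore large for almost all $w$. By Proposition 1.5, $\bar\Phi$ is inertial. By Remark 4.2, it is ramified at infinitely many $w$ and does not factor through a curve. Proposition 4.1 gives an embedding $\Omega v\to L^\ell$ of dimension $>1$ which induces $\bar\Phi$. Its composite with the place of $v$ induces $\Phi$.

For uniqueness, it remains to show that the valuation $u$ of any place inducing $\Phi$ equals $v_N$. It is tame and fixed by $N$. Identify $\Omega u$ with a subfield of $\bar L$, and let $M\subset(L\bar k)^{\rm i}$ be the fixed field of $N$ in $\Omega u$. As $N$ is non-Abelian, it acts non-trivially on $\Omega u$. Hence $M\not\subset\bar k$.

If $N$ fixed a non-trivial tame valuation of $\Omega u$, the principal units of $M$ would be $\ell$-divisible and hence constant. They generate $M$ as a field, a contradiction. So the image of $N$ in $G^\ell_{Ku}$ is non-local, and $u=v_N$. ∎

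### C) *Proof of Theorem 2 and of the Corollary*

The group $G'=\Phi(G_L)$ is the pro-$\ell$ Galois group of a function field $K'|k'$. It is non-local by the argument just given, since $\ell$-divisible subgroups of $(K'^{\,\rm i})^\times$ consist of elements algebraic over $k'$.

Suppose $N\ne1$. As $N$ is normal in $G'$, it fixes with any valuation all its $G'$-conjugates. So $N$ is non-local by Proposition 1.6 and Lemma 1.2 (1).

By Weissauer's theorem ([F–J], Theorem 13.9.1), a proper finite separable extension of a Galois extension of the Hilbertian field $K'$ is Hilbertian. So the proper open subgroups of $N$ have infinitely many characters of order $\ell$, and $N$ is not finitely generated. By Remark 4.2 (1), $\Phi(T_w)\ne1$ for infinitely many $w$.

To (2): If $N=1$, then $\Phi$ factors through every curve. If $N\neq1$, apply Proposition 4.1.

To (1): The condition is necessary by Theorem 1. If it holds, then $\Phi$ is inertial by Proposition 1.5, and it does not factor through a curve by Remark 4.2 (2). Now apply (2).

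To (3): Let $D_w$ be the decomposition group of $w$ in $G_L$. It has open image in $G_k$, and it acts on the pro-$\ell$ quotient of $T_w$ by the cyclotomic character. So if $\Phi(T_w)\ne1$, then $\Phi(D_w)$ is non-Abelian and has $\Phi(T_w)$ as a procyclic normal subgroup. Apply Proposition 1.5. This proves Theorem 2.

For part 1 of the Corollary, note that every embedding $K^{\rm i}\to L^{\rm i}$ maps $k'$ onto $k$. So it has dimension ${\rm td}(K|k')>1$ and induces an open homomorphism. Its prolongations to $K^\ell$ form one $G^\ell_K$-orbit, which accounts for the inner automorphisms. The assertion now follows from Theorem 2 (1) and the uniqueness in Theorem 1.

For part 2, apply Theorem 1 to the identity of $G^\ell_L$. It shows that the image of $Z_w$ in $G^\ell_L$ is large for almost all $w$, and the same holds for $K$. By Theorem 2 (1), an isomorphism $\Phi$ and its inverse are both induced by embeddings. Their composites induce the identity, so they are powers of Frobenius. Hence the embedding inducing $\Phi$ is an isomorphism $K^\ell\to L^\ell$. It maps $K^{\rm i}$ onto $L^{\rm i}$ and is unique up to Frobenius twists. ∎
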